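# Large-data modified scattering for the long-range defocusing nonlinear Schrödinger equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every solution of $i\partial_tu+\frac12\Delta u=|u|^{2/n}u$ with data in $\Sigma=H^1\cap\mathcal FH^1$ is asymptotic to a free wave with the logarithmic phase correction determined by its asymptotic state. The result holds in every dimension, without smallness or symmetry, and with a power rate. It extends to the powers $8/(5n)<p<2/n$, and to defocusing higher-order perturbations of the critical equation of any size. The main step is a power improvement of the pseudoconformal estimate, obtained by using an optimal transport map as a virial multiplier. The same estimate gives large-data scattering in $\Sigma$ below the Strauss exponent.

## 1. Introduction

Ginibre and Velo [GV2] studied equations $i\partial_tu+\frac12\Delta u=g(|u|^2)u$ whose nonlinear potential decays like $t^{-\gamma}$ with $\gamma\le1$. For Hartree interactions they constructed modified wave operators with no restriction on the size of the asymptotic state.

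The converse question is completeness: does every solution have such asymptotics? They noted that this was known only for small data, and that even less was known for the "more difficult" power nonlinearity, equation (2.1) of their paper. We study that question for large data.

Let $n\ge1$ and $\Sigma=\{f\in H^1(\mathbb R^n):xf\in L^2\}$. Consider

$$i\partial_tu+\tfrac12\Delta u=|u|^pu+\kappa|u|^qu,\qquad u(0)=u_0\in\Sigma. \tag{1.1}$$

Throughout, $0<p\le2$ and $\gamma:=np/2<2$, and one of the following holds.

* **(A)** $\kappa=0$. We set $\delta=\min\{\gamma,\frac{2-\gamma}3\}$.
* **(B)** $p=2/n$, $\kappa>0$, $q>p$ and $(n-2)q<4$. We set $\gamma_1=nq/2$ and $\delta=\min\{\frac13,\frac{\gamma_1-1}{\gamma_1+1}\}$.

In case (A), all terms below involving $q$ or $\gamma_1$ are absent. The long-range case is $\gamma\le1$.

We write $\mathcal Ff=\hat f$ for the unitary Fourier transform, and

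$$U(t)=e^{it\Delta/2},\qquad J(t)=x+it\nabla,\qquad \Theta(t)=\int_1^tr^{-\gamma}\,dr .$$

Constants $C$ depend only on $n,p,q,\kappa$ and an upper bound for $\|u_0\|_\Sigma$.

### Previously known results

**Modified wave operators.** For $p=2/n$ and small states these are due to Ozawa [Oz] and Ginibre–Ozawa [GO]. Large states of finite regularity were treated by Kawamoto–Mizutani [KM] for $n=1$, $4/\sqrt7<p\le2$, and by Shen–Wu [SW] for $p=2/n$, $n\le3$. These works prescribe the behaviour at infinity and do not describe a general solution.

**The Cauchy problem for $p=2/n$.**

* Hayashi–Naumkin [HN] proved modified scattering for small data when $n\le3$.
* Deift–Zhou treated all data for the integrable equation $n=1$ [DZ2], and certain higher-power perturbations of it with a small coefficient [DZ1].
* Cazenave–Naumkin [CN] treated a class of smooth, nonvanishing, highly oscillating data.
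* Georgiev–Ozawa proved a completeness result for $n\le2$ assuming the decay $\|u(t)\|_\infty\lesssim t^{-n/2}$ [GeO1]. For $n=2$ they obtained a local $L^2$ limit of a phase-corrected profile for general data in $\Sigma$, and convergence in $L^r$, $r>2$, for radial data [GeO2].

**The Cauchy problem for $p<2/n$.** Modified scattering was known for special classes of nonvanishing data, either small and analytic [HKN] or highly oscillating; see the account in [SW]. For general data, Carles–Carrapatoso–Hillairet [CCH] proved weak convergence of the rescaled density.

**The Hartree equation.** Xie [Xi] recently proved large-data modified scattering in $L^2$ for the repulsive Coulomb interaction in $\mathbb R^3$. That proof uses the smoothing of the Coulomb kernel, which has no counterpart in (1.1).

**The short-range case.** For $2/n<p<4/n$, all data in $\Sigma$ scatter in $L^2$ [TY] and in $H^1$ [BGTV]. Scattering in $\Sigma$ for all data was known when $p$ is at least the Strauss exponent $p_S(n)$, the positive root of $np^2+(n-2)p=4$ [Ts, CW, NO]. For small-data and conditional results below $p_S(n)$, see [CW, BFGV].

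The basic large-data estimate in this subject is the pseudoconformal bound of Ginibre and Velo [GV1]:

$$\|J(t)u(t)\|_2\le Ct^{(2-\gamma)/2},\qquad t\ge1. \tag{1.2}$$

### New results

**Theorem 1 (modified scattering for all data).** Let $8/(5n)<p\le2/n$, and put $\eta=\frac\delta2-(1-\gamma)>0$. For every $u_0\in\Sigma$ there is a unique $u_+\in L^2$ such that, for $t\ge1$,

$$\Big\|u(t,x)-(it)^{-n/2}\exp\Big(i\frac{|x|^2}{2t}-i\Theta(t)\big|\hat u_+(\tfrac xt)\big|^p\Big)\hat u_+(\tfrac xt)\Big\|_{L^2_x}\le Ct^{-\eta/2}. \tag{1.3}$$

Moreover $u_+\in H^1$, $\hat u_+\in L^{p+2}$, and

$$\big\|u(t)-U(t)\mathcal F^{-1}\big(e^{-i\Theta(t)|\hat u_+|^p}\hat u_+\big)\big\|_{H^1}\to0\qquad(t\to\infty). \tag{1.4}$$

Finally, $\|u_+\|_2=\|u_0\|_2$, and $\frac12\|\nabla u_+\|_2^2$ equals the conserved energy of $u$.

In case (A), $\eta/2=(5\gamma-4)/12$. For $p=2/n$ this gives $\Theta(t)=\log t$ and the error $O(t^{-1/12})$. Case (B) includes the one-dimensional defocusing cubic–quintic equation with arbitrary coupling.

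**Theorem 2 (improved pseudoconformal estimate).** Let $u_0\in\Sigma$ and $t\ge1$.

1. We have $\|J(t)u(t)\|_2\le Ct^{(2-\gamma-\delta)/2}$. In case (A) this reads
$$\|J(t)u(t)\|_2\le C\,t^{\max\{1-\gamma,\ (2-\gamma)/3\}} .$$
2. The densities $t^n|u(t,ty)|^2$ converge to a function $\rho_\infty$ in $L^1((1+|y|^2)dy)$. They converge in $L^{1+p/2}$ with error at most $Ct^{-\delta/2}$.
3. If $\gamma>1/2$, then $|\hat u(t)|^2\to\rho_\infty$ in $L^1$.
4. If $\gamma<1$ and $u_0\ne0$, then $\liminf_{t\to\infty}t^{\gamma-1}\|J(t)u(t)\|_2>0$. Thus for $\gamma\le1/2$, part 1 is sharp for every nonzero solution.

**Theorem 3 (scattering below the Strauss exponent).** Let $n\ge2$ and $\kappa=0$. Let $p_*(n)$ be the positive root of $2np^2+(3n-2)p=12$. If $p_*(n)<p<4/n$, then $U(-t)u(t)$ converges in $\Sigma$ as $t\to\infty$, for every $u_0\in\Sigma$.

We have $p_*(n)<p_S(n)$ for every $n$, because $2np^2+(3n-2)p-12$ equals $(n+2)p_S-4>0$ at $p=p_S$. For example, $p_*(2)\approx1.303$ and $p_*(3)\approx0.946$, whereas $p_S(2)=\sqrt2$ and $p_S(3)=1$.

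**Scope.** We do not prove sharp $L^\infty$ decay or injectivity of $u_0\mapsto u_+$. Nor do we prove that $u_+$ has the weights required in [KM, SW]. For $\gamma\le4/5$ we determine the limiting density but not the phase. The proof does not cover Hartree interactions.

### Method

The pseudoconformal law dissipates kinetic energy only. To obtain a decay rate, one must show that the potential energy not yet "frozen" is also dissipated. We measure this part as the difference between the potential energy and its Moreau–Yosida regularization in the Wasserstein metric, which is the minimization in the Jordan–Kinderlehrer–Otto scheme [JKO].

Differentiating that regularization twice in time gives a virial inequality whose multiplier is an optimal transport map. The pressure term is controlled by McCann's displacement convexity [Mc]. The key observation is that the quantum pressure also has a good sign for this particular map.

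Several ingredients come from elsewhere. The twice-differentiated Monge–Ampère equation is used as in Kolesnikov [Ko]. Testing a positive stress tensor against a transport map is an idea of Serre [Se]. Our Lyapunov function resembles those used for damped convex dynamics [ACR]. Section 6 adapts the duality argument of [TY], with a truncation of the kind also used in [Xi]. The passage to $H^1$ through second moments follows [BGTV].

## 2. Rescaling and regularization

We use the standard theory in $\Sigma$; see [Ca]. Equation (1.1) has a unique solution $u\in C(\mathbb R;\Sigma)$. The functions $u,\nabla u,Ju$ lie locally in time in the admissible Strichartz spaces. Conservation of mass and energy, the virial identity and the pseudoconformal law hold.

For $t\ge1$ define $v$ by $u(t,x)=(it)^{-n/2}e^{i|x|^2/2t}v(t,x/t)$. Then

$$i\partial_tv+\frac1{2t^2}\Delta v=t^{-\gamma}|v|^pv+\kappa t^{-\gamma_1}|v|^qv, \tag{2.1}$$

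$$\|\nabla v(t)\|_2=\|J(t)u(t)\|_2,\qquad \mathcal FU(-t)u(t)=U(1/t)v(t). \tag{2.2}$$

Put $s=1/t\in(0,1]$, $\psi(s)=\overline{v(1/s)}$ and $g=s^{\gamma-2}$. Then

$$i\partial_s\psi+\tfrac12\Delta\psi=g|\psi|^p\psi+\kappa s^{\gamma_1-2}|\psi|^q\psi .$$

A dot denotes the derivative in $\log t$, that is, $-s\,\partial_s$. Set

$$\alpha=\frac p2\in(0,1],\qquad m=1+\alpha,\qquad \rho=|\psi|^2,\qquad P(\rho)=\frac1m\int\rho^m,$$

$$k=\frac{\|\nabla\psi\|_2^2}{2g},\qquad b=\frac{2\kappa\,s^{\gamma_1-\gamma}}{q+2}\|\psi\|_{q+2}^{q+2},\qquad E=k+b+P(\rho).$$

The pseudoconformal law is

$$\dot E=-(2-\gamma)k-(\gamma_1-\gamma)b. \tag{2.3}$$

In particular $E\le C$, which contains (1.2). Our first goal is $k+b\le Cs^\delta$.

Define the current and the stress tensor by

$$j=\operatorname{Im}(\bar\psi\nabla\psi),\qquad R=\operatorname{Re}(\nabla\psi\otimes\nabla\bar\psi)+\frac{\kappa q\,s^{\gamma_1-2}}{q+2}|\psi|^{q+2}I .$$

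The usual local conservation laws hold in distributions:

$$\partial_s\rho+\operatorname{div}j=0,\qquad \partial_sj+\operatorname{div}R-\tfrac14\nabla\Delta\rho+g\frac\alpha m\nabla\rho^m=0. \tag{2.4}$$

They follow by mollifying the equation in space and passing to the limit with the local Strichartz bounds. The functions $\rho,j,R,\rho^m$ are continuous in $s$ with values in $L^1$, and

$$\int\operatorname{tr}R=g(2k+\gamma_1b). \tag{2.5}$$

To avoid vacuum and noncompactness, we move (2.4) to a large torus. For $L\ge1$ let $\mathbb T=\mathbb R^n/L\mathbb Z^n$ and $Q_L=[-L/2,L/2)^n$. Let $G_L$ be the centred Gaussian probability density with covariance $L^{-1}I$, and define

$$\Gamma a=\sum_{z\in L\mathbb Z^n}(G_L*a)(\cdot+z).$$

The operator $\Gamma$ maps $L^1(\mathbb R^n)$ continuously into $C^\infty(\mathbb T)$. It has a strictly positive kernel, preserves integrals and commutes with derivatives. Set

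$$\varrho=\Gamma\rho,\qquad w=\frac{\Gamma j}{\varrho},\qquad \pi=\Gamma(\rho^m),\qquad \varepsilon(s)=\|\pi-\varrho^m\|_{L^1(\mathbb T)} .$$

We assume $u_0\ne0$, so $\varrho>0$. By (2.4), $\varrho$ is $C^2$ and $w$ is $C^1$ in $s$, with values in $C^\infty(\mathbb T)$. We use $P$ for densities on $\mathbb T$ as well. Then $|P(\varrho)-P(\rho)|\le\varepsilon$.

We have $\bar\psi\nabla\psi=\frac12\nabla\rho+ij$. For $e\in\mathbb R^n$, Cauchy–Schwarz gives $|\Gamma(\bar\psi\,e\cdot\nabla\psi)|^2\le\varrho\,\Gamma(|e\cdot\nabla\psi|^2)$. Hence

$$S_0:=\Gamma R-\varrho\,w\otimes w-\frac{\nabla\varrho\otimes\nabla\varrho}{4\varrho}\ge0,\qquad \int_{\mathbb T}\varrho|w|^2\le2gk. \tag{2.6}$$

**Lemma 4.** As $L\to\infty$, we have $1_{Q_L}\varrho(s)\to\rho(s)$ in $L^m(\mathbb R^n)$ and $\varepsilon(s)\to0$, uniformly on compact subsets of $(0,1]$.

*Proof.* The embedding $H^1\subset L^{2m}$ holds on cubes of side at least $1$ with a uniform constant. Therefore

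$$\|\Gamma(\varphi_1\bar\varphi_2)\|_{L^m(\mathbb T)}\le\sum_{z\in L\mathbb Z^n}\|\varphi_1\|_{L^{2m}(Q_L+z)}\|\varphi_2\|_{L^{2m}(Q_L+z)}\le C\|\varphi_1\|_{H^1}\|\varphi_2\|_{H^1}.$$

Also, $\Gamma$ is a contraction in $L^1$. So the maps

$$\varphi\mapsto1_{Q_L}\Gamma(|\varphi|^2)\in L^m,\qquad \varphi\mapsto1_{Q_L}\Gamma(|\varphi|^{2m})\in L^1$$

are Lipschitz on bounded subsets of $H^1$, uniformly in $L$. For $\varphi\in C_c^\infty$ they converge to $|\varphi|^2$ and $|\varphi|^{2m}$. Hence they converge uniformly on compact subsets of $H^1$, and $\psi$ is continuous with values in $H^1$. ∎

## 3. The proximal density

In this section $\varrho$ is any smooth positive function on $\mathbb T$, and $\tau>0$. Integrals are over $\mathbb T$. For densities of equal mass, $W_2^2$ denotes the infimum of the integral of $\operatorname{dist}(x,y)^2$ over all couplings.

We use the following theorem of Cordero-Erausquin [CE], which rests on Caffarelli's regularity theory.

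> Let $\mu,\varrho$ be strictly positive Hölder continuous densities on $\mathbb T$. Suppose that $h$ is periodic, $|x|^2/2+h$ is convex, and $x+\nabla h$ pushes $\mu$ forward to $\varrho$. Then $h\in C^{2,\beta}$ for some $\beta>0$, and $\varrho(x+\nabla h)\det(I+\nabla^2h)=\mu$.

**Lemma 5.** There is a unique smooth positive $\mu$ on $\mathbb T$ such that $h=\tau\mu^\alpha$ satisfies

$$I+\nabla^2h>0,\qquad \varrho(x+\nabla h)\det(I+\nabla^2h)=\mu. \tag{3.1}$$

If $(\varrho,\tau)\in C^\infty(\mathbb T)\times(0,\infty)$ depends in a $C^2$ way on a parameter, so does $h\in C^{2,1/2}(\mathbb T)$.

*Proof.* Regard (3.1) as an equation for $h>0$, with $\mu=(h/\tau)^{1/\alpha}$.

Let $h_1,h_2$ be two solutions. At a maximum of $h_1-h_2$ the gradients agree and $\nabla^2h_1\le\nabla^2h_2$. The equation then gives $\mu_1\le\mu_2$ at that point. Hence $h_1\le h_2$ everywhere, and uniqueness follows by symmetry.

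The linearization of the logarithm of (3.1) is

$$\varphi\mapsto(I+\nabla^2h)^{-1}:\nabla^2\varphi+(\nabla\log\varrho)(x+\nabla h)\cdot\nabla\varphi-\frac{\varphi}{\alpha h}.$$

This is an isomorphism $C^{2,1/2}\to C^{0,1/2}$, by the maximum principle and Schauder theory. The implicit function theorem gives local solvability and the dependence on parameters. Every $C^{2,\beta}$ solution is smooth by elliptic regularity.

For existence, join the mean value of $\varrho$ to $\varrho$ by a segment $\varrho_\theta$, $0\le\theta\le1$. The set of $\theta$ for which (3.1) is solvable contains $0$ and is open. We show that it is closed.

Evaluating (3.1) at the extrema of $h$ gives $\min\varrho\le\mu\le\max\varrho$. Periodicity and $\nabla^2h>-I$ give a uniform Lipschitz bound on $h$. So if solutions $h_i$ exist for $\theta_i\to\theta$, a subsequence converges uniformly to a positive Lipschitz function $h$. By convexity, $\nabla h_i\to\nabla h$ almost everywhere.

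Thus $x+\nabla h$ pushes the positive Lipschitz density $(h/\tau)^{1/\alpha}$ forward to $\varrho_\theta$. By the quoted theorem, $h$ solves (3.1) for $\varrho_\theta$. ∎

Let $T$ be the inverse of the diffeomorphism $x\mapsto x+\nabla h(x)$. It is the gradient of the Legendre transform of $|x|^2/2+h$. The function $T(y)-y$ is periodic, and $T$ pushes $\varrho$ forward to $\mu$. The matrix $M=\nabla T$ is symmetric and positive definite, with

$$\varrho=\mu(T)\det M,\qquad M^{-1}=I+(\nabla^2h)(T). \tag{3.2}$$

Define

$$\omega=\frac1{2\tau}\int|T(y)-y|^2\varrho\,dy=\frac1{2\tau}\int|\nabla h|^2\mu\,dx,\qquad F=P(\mu)+\omega .$$

**Lemma 6.**

(a) $F\le P(\nu)+W_2^2(\varrho,\nu)/(2\tau)$ for every density $\nu$ with the same mass as $\varrho$.

(b) $P(\varrho)-F\ge\omega$.

(c) For every continuous $\pi\ge0$,
$$\frac\alpha m\int\pi\,(\operatorname{tr}M-n)\ge P(\varrho)-P(\mu)-n\|\pi-\varrho^m\|_1 .$$

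*Proof.* (a) The convex function $x\mapsto h(x)+\frac12|x-y|^2$ is minimal at $x=T(y)$. Since $h$ is periodic,

$$h(x)+\tfrac12\operatorname{dist}(x,y)^2\ge h(T(y))+\tfrac12|T(y)-y|^2 .$$

Integrating against couplings of $\nu$ and $\varrho$ gives $\int h\nu+\frac12W_2^2(\varrho,\nu)\ge\int h\mu+\tau\omega$. Convexity of $P$ gives $\tau P(\nu)\ge\tau P(\mu)+\int h(\nu-\mu)$. Adding the two inequalities proves (a).

(b) Every positive definite matrix $B$ satisfies

$$1-(\det B)^{-\alpha}\le\alpha\log\det B\le\alpha(\operatorname{tr}B-n). \tag{3.3}$$

Changing variables and using (3.3), we find

$$P(\varrho)=\frac1m\int\mu^m\det(I+\nabla^2h)^{-\alpha}\ge P(\mu)-\frac\alpha m\int\mu^m\Delta h=P(\mu)+\frac1\tau\int\mu|\nabla h|^2 .$$

The right side equals $F+\omega$.

(c) Put $\zeta=\max\{1-(\det M)^{-\alpha},-\alpha n\}$. Then $|\zeta|\le n$. By (3.3) and $\operatorname{tr}M>0$, we also have $\zeta\le\alpha(\operatorname{tr}M-n)$. Hence

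$$\frac\alpha m\int\pi(\operatorname{tr}M-n)\ge\frac1m\int\pi\zeta\ge\frac1m\int\varrho^m\big(1-(\det M)^{-\alpha}\big)-n\|\pi-\varrho^m\|_1 .$$

By (3.2), $\int\varrho^m(\det M)^{-\alpha}=\int\varrho\,\mu(T)^\alpha=\int\mu^m$, which proves (c). ∎

The next lemma controls the quantum pressure.

**Lemma 7.** With $V=-\log\varrho$,

$$\int\varrho\,\nabla^2V:M\ \ge\ (1-\alpha)\int\frac{|\nabla\mu|^2}{\mu}\ \ge\ 0 .$$

*Proof.* Put $Z=-\log\mu$ and

$$\mathcal L\varphi=M^{-1}:\nabla^2\varphi-(\nabla Z)(T)\cdot\nabla\varphi .$$

We have $\varrho M^{-1}=\mu(T)\operatorname{cof}M$, and the cofactor matrix of a gradient is divergence free. It follows that $\varrho\,\mathcal L\varphi=\operatorname{div}(\varrho M^{-1}\nabla\varphi)$.

By (3.2), $V=Z(T)-\log\det M$. Differentiate twice, using that $M$ is a Hessian:

$$\partial_i\partial_lV=\big(M(\nabla^2Z)(T)M\big)_{il}-\mathcal LM_{il}+H_{il},\qquad H_{il}=\operatorname{tr}\big(M^{-1}\partial_iM\,M^{-1}\partial_lM\big).$$

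The matrix $H$ is the Gram matrix of the symmetric matrices $M^{-1/2}\partial_iM\,M^{-1/2}$. Hence $H:M\ge0$. Also, for each $i,l$,

$$-\int\varrho\,M_{il}\,\mathcal LM_{il}=\int\varrho\,M^{-1}\nabla M_{il}\cdot\nabla M_{il}\ge0 .$$

Consequently

$$\int\varrho\,\nabla^2V:M\ge\int\varrho\,\operatorname{tr}\big((\nabla^2Z)(T)M^3\big). \tag{3.4}$$

We now use the relation $h=\tau\mu^\alpha$. It gives

$$\nabla^2Z=-\frac{\nabla^2h}{\alpha h}+\frac{\nabla h\otimes\nabla h}{\alpha h^2},\qquad\text{so}\qquad(\nabla^2Z)(T)\ge\frac{I-M^{-1}}{\alpha h(T)} .$$

For every $\lambda>0$,

$$(\lambda^3-\lambda^2)-(1-\lambda^{-1})=\frac{(\lambda-1)(\lambda^3-1)}\lambda\ge0 .$$

Applying this to the eigenvalues of $M$, we obtain

$$\operatorname{tr}\big((\nabla^2Z)(T)M^3\big)\ge\frac{\operatorname{tr}(M^3-M^2)}{\alpha h(T)}\ge\frac{\operatorname{tr}(I-M^{-1})}{\alpha h(T)}=-\Big(\frac{\Delta h}{\alpha h}\Big)(T).$$

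The right side of (3.4) is therefore at least

$$-\frac1\alpha\int\mu^{1-\alpha}\Delta(\mu^\alpha)=(1-\alpha)\int\frac{|\nabla\mu|^2}\mu .\qquad∎$$

## 4. A Lyapunov function

Fix $L$. Apply Section 3 to $\varrho(s)=\Gamma\rho(s)$ with $\tau(s)=cs^\gamma$, where $c>0$ will be chosen independently of $L$. By Lemma 5, $F$ and $\omega$ are $C^2$ functions of $s$. Put

$$D=P(\rho)-F .$$

By Lemma 6(b), $D+\varepsilon\ge\omega\ge0$.

**Proposition 8.** We have

$$|\dot F-\gamma\omega|\le2\sqrt{k\omega/c}, \tag{4.1}$$

$$c\ddot F+c(1-2\gamma)\dot F\le2k+\gamma_1b-D-\big(1+c\gamma(\gamma-1)\big)\omega+(n+1)\varepsilon. \tag{4.2}$$

*Proof.* Put $\Phi=\tau F$. Fix $s_0\in(0,1)$, and let $\mu,T,M$ be the objects of Section 3 at time $s_0$. Let $X_s$ be the flow of $w$, lifted to $\mathbb R^n$, with $X_{s_0}=\mathrm{id}$. By the continuity equation, $X_s$ pushes $\varrho(s_0)$ forward to $\varrho(s)$.

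The pair $(X_s,T)$ thus defines a coupling of $\varrho(s)$ and $\mu$. Lemma 6(a) at time $s$ gives

$$\Phi(s)\le\tau(s)P(\mu)+\frac12\int|X_s(y)-T(y)|^2\varrho(s_0,y)\,dy .$$

Both sides are $C^2$ in $s$, and they agree at $s_0$. Hence, at $s_0$,

$$\Phi_s=\tau_sP(\mu)+\int\varrho\,w\cdot(y-T), \tag{4.3}$$

$$\Phi_{ss}\le\tau_{ss}P(\mu)+\int\varrho|w|^2+\int\varrho\,(w_s+w\cdot\nabla w)\cdot(y-T). \tag{4.4}$$

Equation (4.3) says that $\dot F=\gamma\omega-\frac s\tau\int\varrho\,w\cdot(y-T)$. By (2.6), the last term is at most $\frac s\tau\sqrt{2gk}\sqrt{2\tau\omega}=2\sqrt{k\omega/c}$ in absolute value. This proves (4.1).

Apply $\Gamma$ to (2.4), and use $\varrho\nabla^2V=\nabla\varrho\otimes\nabla\varrho/\varrho-\nabla^2\varrho$. This gives

$$\varrho(w_s+w\cdot\nabla w)=-\operatorname{div}S,\qquad S=S_0+\tfrac14\varrho\nabla^2V+g\frac\alpha m\pi I .$$

So the last integral in (4.4) equals $\int S:(I-M)$. By the definition of $S_0$ and (2.5),

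$$\int\varrho|w|^2+\int\operatorname{tr}\big(S_0+\tfrac14\varrho\nabla^2V\big)=\int\operatorname{tr}\Gamma R=g(2k+\gamma_1b).$$

Therefore

$$\Phi_{ss}-\tau_{ss}P(\mu)\le g(2k+\gamma_1b)-\int S_0:M-\frac14\int\varrho\nabla^2V:M-g\frac\alpha m\int\pi(\operatorname{tr}M-n).$$

The first two integrals are nonnegative, by (2.6) and Lemma 7. For the third, use Lemma 6(c) and $P(\varrho)-P(\mu)\ge D+\omega-\varepsilon$. We get

$$\Phi_{ss}-\tau_{ss}P(\mu)\le g\big(2k+\gamma_1b-D-\omega+(n+1)\varepsilon\big).$$

Finally,

$$\Phi_{ss}=cg\big(\ddot F+(1-2\gamma)\dot F+\gamma(\gamma-1)F\big),\qquad\tau_{ss}=cg\,\gamma(\gamma-1).$$

Since $F-P(\mu)=\omega$, this proves (4.2). ∎

**Proposition 9.** For a suitable $c=c(\gamma,\delta)$, and with $C$ independent of $L$,

$$k(s)+b(s)+D(s)\le Cs^\delta+C\sup_{[s,1]}\varepsilon,\qquad 0<s\le1. \tag{4.5}$$

*Proof.* Define

$$\Lambda=E-F+\delta c\dot F=k+b+D+\delta c\dot F .$$

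By (2.3) and (4.2),

$$\begin{aligned}\dot\Lambda+\delta\Lambda\le{}&-(2-\gamma-3\delta)k-\big(\gamma_1-\gamma-\delta(1+\gamma_1)\big)b\\&-\big(1-\delta c(2\gamma-1+\delta)\big)\dot F-\delta\big(1+c\gamma(\gamma-1)\big)\omega+C\varepsilon .\end{aligned} \tag{4.6}$$

*Case $\gamma>1/2$.* Take $c=1/\big(\delta(2\gamma-1+\delta)\big)$, so that the $\dot F$ term vanishes. The $k$ and $b$ terms are nonpositive by the definition of $\delta$. The $\omega$ term is nonpositive because $\gamma+\delta>1$ and

$$1+c\gamma(\gamma-1)=c(\gamma+\delta)(\gamma+\delta-1).$$

*Case $\gamma\le1/2$.* Here $\delta=\gamma$ and $b=0$. Take $c=1/(\gamma(1-\gamma))$, so that the $\omega$ term vanishes. By (4.1), the remaining terms other than $C\varepsilon$ are

$$-(2-4\gamma)\Big(k+\frac{\dot F}{1-\gamma}\Big)\le-(2-4\gamma)\Big(\sqrt k-\sqrt{\frac{\gamma\omega}{1-\gamma}}\Big)^2\le0 .$$

In both cases $\dot\Lambda+\delta\Lambda\le C\varepsilon$. We have $\omega\le F\le P(\varrho)\le E+\varepsilon$, so (4.1) gives $\Lambda\le C(E+\varepsilon)$ at $s=1$. Integration yields

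$$\Lambda(s)\le Cs^\delta+C\sup_{[s,1]}\varepsilon .$$

It remains to bound $\Lambda$ from below. Since $\delta\le\gamma$, (4.1) gives

$$k+\delta c\dot F\ge k+\delta^2c\,\omega-2\delta\sqrt{ck\omega}=\big(\sqrt k-\delta\sqrt{c\omega}\big)^2 .$$

Thus

$$\Lambda+\varepsilon\ge\big(\sqrt k-\delta\sqrt{c\omega}\big)^2+b+(D+\varepsilon).$$

All three terms are nonnegative, and the last dominates $\omega$. Hence $k+b+D\le C(\Lambda+\varepsilon)$. ∎

## 5. Proof of Theorem 2

**Part 1.** The quantities $k$ and $b$ do not depend on $L$, and $D\ge-\varepsilon$. Letting $L\to\infty$ in (4.5) and using Lemma 4 gives

$$k(s)+b(s)\le Cs^\delta. \tag{5.1}$$

Since $\|J(t)u(t)\|_2^2=2t^{2-\gamma}k$, this is part 1.

**Part 2.** Let $s/2\le s'\le s\le1$ and $\nu=\frac12(\varrho(s)+\varrho(s'))$. The flow of $w$ couples $\varrho(s)$ and $\varrho(s')$. By (2.6) and (5.1),

$$W_2^2(\varrho(s),\nu)\le\tfrac12W_2^2(\varrho(s),\varrho(s'))\le\frac12\Big(\int_{s'}^s\sqrt{2gk}\Big)^2\le Cs^{\gamma+\delta}.$$

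Lemma 6(a) and (4.5) now give

$$P(\rho(s))=F(s)+D(s)\le P(\nu)+Cs^\delta+o(1)\qquad(L\to\infty).$$

The same argument applies to $P(\rho(s'))$. Add the two inequalities and let $L\to\infty$. With $\rho_1=\rho(s)$ and $\rho_2=\rho(s')$, we obtain

$$P(\rho_1)+P(\rho_2)-2P\Big(\frac{\rho_1+\rho_2}2\Big)\le Cs^\delta .$$

Since $1<m\le2$, the second derivative of $r^m/m$ is at least $\alpha(\rho_1+\rho_2)^{m-2}$ for $r$ between $\rho_1$ and $\rho_2$. Hence

$$\int(\rho_1+\rho_2)^{m-2}(\rho_1-\rho_2)^2\le Cs^\delta .$$

By Hölder's inequality and $P(\rho)\le C$,

$$\|\rho_1-\rho_2\|_m^2\le\|\rho_1+\rho_2\|_m^{2-m}\int(\rho_1+\rho_2)^{m-2}(\rho_1-\rho_2)^2\le Cs^\delta .$$

Summing over dyadic intervals produces $\rho_\infty\in L^m$ with

$$\|\rho(s)-\rho_\infty\|_m+\|\rho(s)^m-\rho_\infty^m\|_1\le Cs^{\delta/2}. \tag{5.2}$$

For the weighted convergence, put $\zeta_r=(|y|-r)_+$. The continuity equation gives $\big|\frac d{ds}\|\zeta_r\psi\|_2^2\big|\le2\|\zeta_r\psi\|_2\|\nabla\psi\|_2$. Since $\|\nabla\psi(s)\|_2\le Cs^{\gamma/2-1}$,

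$$\|\zeta_r\psi(s)\|_2\le\|\zeta_r\psi(s_0)\|_2+Cs_0^{\gamma/2},\qquad 0<s\le s_0 .$$

Choosing first $s_0$ small and then $r$ large makes $\int_{|y|>2r}|y|^2\rho(s)$ arbitrarily small, uniformly for $s\le s_0$. Together with (5.2), this gives convergence in $L^1((1+|y|^2)dy)$.

**Part 3.** By (2.2), $|\hat u(t)|=|U(1/t)v(t)|$. By Plancherel's theorem and part 1,

$$\|U(1/t)v(t)-v(t)\|_2\le t^{-1/2}\|\nabla v(t)\|_2\le Ct^{(1-\gamma-\delta)/2}. \tag{5.3}$$

This tends to zero when $\gamma>1/2$, so part 3 follows from part 2.

**Part 4.** Here $\kappa=0$, and the virial identity reads

$$\frac d{ds}\int y\cdot j=s^{\gamma-2}\big(2k+\gamma P(\rho)\big).$$

We have $P(\rho(s))\to P(\rho_\infty)>0$, because $\int\rho_\infty=\|u_0\|_2^2>0$. Integrating from $s$ to $1$ gives $\liminf_{s\to0}s^{1-\gamma}\big|\int y\cdot j\big|>0$. On the other hand $\big|\int y\cdot j\big|\le\|y\psi\|_2\|\nabla\psi\|_2$, and $\|y\psi\|_2$ is bounded by part 2. ∎

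## 6. Proof of Theorem 1

We now have $4/5<\gamma\le1$. By (5.1) and (5.2),

$$\|\nabla v(t)\|_2^2\le Ct^{2-\gamma-\delta},\qquad\kappa\|v(t)\|_{q+2}^{q+2}\le Ct^{\gamma_1-\gamma-\delta},\qquad\big\||v(t)|^{p+2}-\rho_\infty^m\big\|_1\le Ct^{-\delta/2}. \tag{6.1}$$

We also use the elementary inequality

$$|a_1^\alpha-a_2^\alpha|\max(a_1,a_2)\le|a_1^m-a_2^m|,\qquad a_1,a_2\ge0. \tag{6.2}$$

**Step 1: comparison with the nonlinear ODE on a dyadic interval.** Fix $t_0\ge1$ and write $v_0=v(t_0)$. For $t_0\le t\le2t_0$ put $\vartheta=\Theta(t)-\Theta(t_0)$, so that $0\le\vartheta\le t_0^{1-\gamma}$.

Let $\chi$ be smooth, with $0\le\chi\le1$, $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. For $N\ge1$ define

$$\varphi(t)=\chi(|v_0|^p/N)\,e^{-i\vartheta|v_0|^p}v_0 .$$

The map $z\mapsto\chi(|z|^p/N)e^{-i\vartheta|z|^p}z$ is $C^1$ on $\mathbb C$, with derivative bounded by $C(1+N\vartheta)$. We have $\varphi\in C^1([t_0,2t_0];H^1)$ and

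$$i\partial_t\varphi=t^{-\gamma}|v_0|^p\varphi,\qquad|\varphi|\le|v_0|,\qquad\|\nabla\varphi\|_2\le CNt_0^{1-\gamma}\|\nabla v_0\|_2 .$$

The cost of the truncation is

$$\|\varphi(t)-e^{-i\vartheta|v_0|^p}v_0\|_2^2\le N^{-1}\|v_0\|_{p+2}^{p+2}\le C/N. \tag{6.3}$$

Pair (2.1), which holds in $H^{-1}$, with $\varphi$. This gives

$$\Big|\frac d{dt}\langle v,\varphi\rangle\Big|\le\frac{\|\nabla v\|_2\|\nabla\varphi\|_2}{2t^2}+t^{-\gamma}\int\big||v|^p-|v_0|^p\big|\,|v||v_0|+\kappa t^{-\gamma_1}\|v\|_{q+2}^{q+1}\|v_0\|_{q+2}.$$

By (6.1) and (6.2), the three terms are bounded respectively by

$$CNt_0^{1-2\gamma-\delta},\qquad Ct_0^{-\gamma-\delta/2},\qquad Ct_0^{-\gamma-\delta}.$$

The norms $\|v(t)\|_2$ and $\|\varphi(t)\|_2$ are constant. Integrate from $t_0$ to $t$, use (6.3) at $t_0$, and recall that $2\eta=\delta-2(1-\gamma)$. We obtain

$$\|v(t)-\varphi(t)\|_2^2\le C\big(N^{-1}+Nt_0^{-2\eta}+t_0^{-\eta}\big).$$

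Take $N=t_0^\eta$ and use (6.3) again:

$$\|v(t)-e^{-i\vartheta|v_0|^p}v_0\|_2^2\le Ct_0^{-\eta}. \tag{6.4}$$

**Step 2: the limiting phase.** By $|e^{ia}-1|^2\le2|a|$, (6.2) and (6.1),

$$\big\|\big(e^{-i\vartheta|v_0|^p}-e^{-i\vartheta\rho_\infty^\alpha}\big)v_0\big\|_2^2\le2\vartheta\int\big||v_0|^p-\rho_\infty^\alpha\big|\,|v_0|^2\le Ct_0^{1-\gamma-\delta/2}=Ct_0^{-\eta}.$$

Set $f(t)=e^{i\Theta(t)\rho_\infty^\alpha}v(t)$. The last estimate and (6.4) give

$$\|f(t)-f(t_0)\|_2\le Ct_0^{-\eta/2},\qquad t_0\le t\le2t_0 .$$

Summing over dyadic intervals, we find $f_+\in L^2$ with $\|f(t)-f_+\|_2\le Ct^{-\eta/2}$. Necessarily $|f_+|^2=\rho_\infty$. Thus $u_+=\mathcal F^{-1}f_+$ satisfies (1.3).

Theorem 2, part 2, gives $u_+\in H^1$, $\hat u_+\in L^{p+2}$ and $\|u_+\|_2=\|u_0\|_2$. Any state satisfying (1.3) has $|\hat u_+|=\lim|v(t)|$, and then $\hat u_+=\lim f(t)$. This proves uniqueness.

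**Step 3: convergence in $H^1$.** Put $\tilde f(t)=e^{i\Theta(t)\rho_\infty^\alpha}\mathcal FU(-t)u(t)$. By (2.2) and (5.3), $\tilde f(t)\to f_+$ in $L^2$.

We have $\|y\tilde f(t)\|_2=\|\nabla u(t)\|_2$. Since $i\nabla u=(Ju-xu)/t$,

$$\big|\,\|\nabla u(t)\|_2-\|yv(t)\|_2\big|\le t^{-1}\|J(t)u(t)\|_2\to0 .$$

Theorem 2, part 2, gives $\|yv(t)\|_2\to\|yf_+\|_2$. So $y\tilde f(t)$ converges weakly to $yf_+$ and the norms converge. The convergence is therefore strong, which proves (1.4).

Finally, the potential energy of $u(t)$ is $t^{-\gamma}(P(\rho)+b)$, which tends to zero. Hence the conserved energy equals $\lim\frac12\|\nabla u(t)\|_2^2=\frac12\|\nabla u_+\|_2^2$. ∎

## 7. Proof of Theorem 3

Here $1<\gamma<2$ and $p<2$, so Theorem 2 gives $\|\nabla v(t)\|_2\le Ct^{(2-\gamma)/3}$.

Take $r=2n/(n-2)$ if $n\ge3$, and $r$ finite and large if $n=2$. Put $\theta=\frac n2-\frac nr$. By the Gagliardo–Nirenberg inequality,

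$$\|u(t)\|_r=t^{-\theta}\|v(t)\|_r\le Ct^{-\theta}\|\nabla v(t)\|_2^\theta\le Ct^{-\theta(1+\gamma)/3}.$$

Define $a\in(p,\infty)$ by $\frac2a+\frac nr=\frac2p$. Then $\int_1^\infty\|u(t)\|_r^a\,dt<\infty$ provided that

$$\frac{\theta(1+\gamma)}3>\frac1a=\frac1p-\frac n4+\frac\theta2 .$$

For $\theta=1$ this condition is exactly $2np^2+(3n-2)p>12$. It therefore holds for $n\ge3$, and for $n=2$ when $r$ is large enough.

Define $(a_0,r_0)$ by $1-\frac2{a_0}=\frac pa$ and $1-\frac2{r_0}=\frac pr$. Then $\frac2{a_0}+\frac n{r_0}=\frac n2$ and $2<a_0<\infty$, so the pair is admissible.

For $A\in\{1,\nabla,J\}$ we have $|A(|u|^pu)|\le C|u|^p|Au|$. On a bounded interval $\mathcal I=[t_1,t_2]\subset[1,\infty)$, Hölder's inequality gives

$$\|A(|u|^pu)\|_{L^{a_0'}(\mathcal I;L^{r_0'})}\le C\|u\|_{L^a(\mathcal I;L^r)}^p\|Au\|_{L^{a_0}(\mathcal I;L^{r_0})}. \tag{7.1}$$

Choose $t_1$ so large that $\|u\|_{L^a([t_1,\infty);L^r)}$ is small. The Strichartz estimates and (7.1) then bound $\|Au\|_{L^{a_0}(\mathcal I;L^{r_0})}$ uniformly in $t_2$. By (7.1), $A(|u|^pu)\in L^{a_0'}([t_1,\infty);L^{r_0'})$.

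Duhamel's formula and the dual Strichartz estimate now show that $U(-t)Au(t)$ is Cauchy in $L^2$ as $t\to\infty$. Since $U(-t)J(t)=xU(-t)$, this is convergence of $U(-t)u(t)$ in $\Sigma$. ∎
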